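\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Hess}{\operatorname{Hess}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\title{On the Classification of Singular Riemannian Foliations of Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

The purpose of this paper is to classify the singular Riemannian foliations of Euclidean space in terms of those of round spheres, and to decide which of them are homogeneous.

A \emph{transnormal system} on $\R^N$ is a partition $\F$ into connected, injectively immersed, smooth submanifolds, the \emph{leaves}, such that a line perpendicular to the leaf at one of its points is perpendicular to the leaves at all of its points (cf.\ \cite{Bn}). It is a \emph{singular Riemannian foliation} \cite{Mol} if, in addition, every vector tangent to a leaf extends locally to a smooth vector field tangent to the leaves. If the leaves are moreover \emph{closed}, by which we mean properly embedded, we obtain the \emph{equidistant foliations} of Boltner \cite{Bol}. We make no closedness assumption, and we use the vector fields only in the last section.

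The orbits of a connected Lie group of isometries form the \emph{homogeneous} examples. Spheres also carry many inhomogeneous ones \cite{FKM,Ra2}, and these have not been classified. Any foliation of a sphere gives rise to noncompact examples as follows. Its cone is a singular Riemannian foliation $\G$ of $\R^n$ with $\{0\}$ as a leaf. If $\Psi\colon\R^k\to\operatorname{SO}(n)$ is a Lie group homomorphism whose values permute the leaves of $\G$, then the sets
\[
 \{(x,\Psi(x)y)\mid x\in\R^k,\ y\in G\},\qquad G\in\G,
\]
form a singular Riemannian foliation $\F(\G,\Psi)$ of $\R^k\times\R^n$. This screw motion construction appears in \cite[Sect.~5.2]{Bol}.

For \emph{regular} foliations it is known that nothing else occurs. This is the theorem of Gromoll and Walschap \cite{GW1,GW2}, whose proof was completed by Speran\c{c}a and Weil \cite{SW}, together with the theorem of Florit, Goertsches, Lytchak and T\"oben \cite{FGLT} that the leaves are the fibres of a submersion.

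In the singular case Boltner showed that an equidistant foliation has an affine leaf \cite[Thm.~2.1]{Bol}. Intersecting the leaves with the normal spaces of this leaf, he obtained an \emph{induced foliation} $\tilde\F$. He proved that $\F$ is homogeneous provided that $\tilde\F$ is equidistant, that it is homogeneous in each normal space, and that the isometry group of the latter foliation satisfies a further condition \cite[Thm.~5.5]{Bol}. He conjectured that $\tilde\F$ is always equidistant, and that homogeneity in a normal space always implies homogeneity of $\F$. We know of no later progress on these conjectures.

We prove both of them, as consequences of the following two results.
\begin{itemize}
\item \emph{Every transnormal system on $\R^N$ has an affine leaf, and the translations along this leaf permute the leaves} (Theorem~\ref{main}).
\item \emph{Every singular Riemannian foliation of $\R^N$, with closed leaves or not, is congruent to some $\F(\G,\Psi)$} (Theorem~\ref{class}).
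\end{itemize}
The proofs do not use the results on regular foliations quoted above, and they yield a new proof of them. The paper is arranged as follows.

\medskip
In \textsc{Section~\ref{S1}} we develop the local theory of transnormal systems on $\R^N$, working with the set of horizontal vectors as a subset of a symplectic vector space.

\medskip
\textsc{Section~\ref{S2}} contains the main argument. A soul construction gives an affine subspace made up of leaves. It allows us to slide horizontal vectors parallel to this subspace, and a volume count shows that sliding does not distort the leaves. The idea of playing the polynomial behaviour of the volume form of the leaves against its boundedness comes from \cite{GW2}. Here we evaluate the resulting identity at imaginary times, which removes any need for a nondegeneracy assumption on the O'Neill tensor.

\medskip
In \textsc{Section~\ref{S3}} we describe the induced foliation. This proves the first conjecture and classifies the transnormal systems with closed leaves.

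\medskip
Finally, in \textsc{Section~\ref{S4}} we construct the screw motions and derive the homogeneity results.

\section{Preliminaries}\label{S1}

Throughout, $\F$ is a transnormal system on $E=\R^N$. For singular Riemannian foliations and for closed leaves the results of this section are known, see \cite{Mol,AT,AR1,Bol,KL,MR2,LW}. They do not seem to be available for arbitrary transnormal systems, so we include proofs.

We write $F_p$ for the leaf through $p$, and $\V_p=T_pF_p$ and $\Ho_p=\V_p^\perp$ for the \emph{vertical} and \emph{horizontal} spaces. A union of leaves is called \emph{saturated}. Put
\[
 Z=\{(p,\zeta)\in E\times E\mid\zeta\in\Ho_p\}.
\]
Transnormality says that $Z$ is invariant under the geodesic flow $\gamma_t(p,\zeta)=(p+t\zeta,\zeta)$.

\subsection{Basic Functions and Regular Points}

A smooth function on an open subset of $E$ is \emph{basic} if its gradient is horizontal. A \emph{plaque} at $p$ is a small embedded ball $P\subset F_p$ around $p$. Near $p$ the foot point projection $\Pi$ onto $P$ is smooth, and $f_P=\frac12d_P^2$ has gradient $q-\Pi(q)$ at $q$. So $f_P$ is basic near $p$. Its zero set there is $P$, and its Hessian at $p$ is the orthogonal projection onto $\Ho_p$.

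\begin{Lem}\label{curves}
\begin{enumerate}
\item[(a)] A smooth curve along which all basic functions are locally constant is a smooth curve in one leaf. This applies in particular to vertical curves.
\item[(b)] If a vertical curve $c\colon[0,1)\to E$ converges to $p$, then it ends in a plaque at $p$. In particular the leaves are complete.
\end{enumerate}
\end{Lem}

\begin{proof}
For (a) let $P$ be a plaque at $c(s_0)$. Then $f_P\circ c$ is constant near $s_0$, hence zero. For (b) let $P$ be a plaque at $p$. Then $f_P\circ c$ is eventually constant and tends to zero.
\end{proof}

Call a point \emph{regular} if $\Ho$ is a smooth vector bundle near it, and let $E^\circ$ be the open set of regular points. On $E^\circ$ we have a regular transnormal foliation, that is, a Riemannian foliation.

\begin{Lem}\label{regular}
\begin{enumerate}
\item[(a)] $E^\circ$ is dense.
\item[(b)] Suppose that $\dim F_{p+\eta}=\dim F_p$ for all small $\eta\in\Ho_p$, and that $\V_{p+\eta}\to\V_p$ as $\eta\to0$ in $\Ho_p$. Then $p$ is regular.
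\end{enumerate}
\end{Lem}

\begin{proof}
(a) In a given open set choose a point at which the gradients of basic functions span a space of maximal dimension. Choose basic functions $u_1,\dots,u_r$ whose gradients form a basis of this space, and let $P$ be a plaque at a nearby point $q$. By maximality $\nabla f_P$ lies in the span of the $\nabla u_j$ near $q$. So $f_P$ vanishes, near $q$, on the fibre of $(u_1,\dots,u_r)$ through $q$. This fibre thus agrees with $P$ near $q$, and the $\nabla u_j(q)$ span $\Ho_q$.

(b) Let $P$ and $Q$ be plaques at $p$ and $q=p+\eta$. The field $\nabla f_P$ is normal to $Q$ and equals $\eta$ at $q$. Hence the shape operator $S_{-\eta}$ of $Q$ is the compression of $\Hess f_P$ to $\V_q$, which tends to zero with $\eta$. For small $\eta$ the normal exponential map of $Q$ is therefore a local diffeomorphism at $(q,-\eta)$. Half the squared length of the normal vector then defines a basic function near $p$, with gradient $-\eta$ at $p$.

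Letting $\eta$ run through a basis of $\Ho_p$, we get a submersion near $p$ with basic components and fibres of dimension $\dim F_p$. After shrinking its domain, each fibre $M$ is connected and contains a point $p+\eta$ with $\eta\in\Ho_p$ small. The set $M\cap F_{p+\eta}$ is open in $M$ for dimension reasons. By Lemma~\ref{curves}(b) no smooth path in $M$ can leave it. So $M$ is an open part of a leaf, and $p$ is regular.
\end{proof}

\subsection{The Set of Horizontal Vectors}

Equip $E\times E$ with the symplectic form $\omega((a,b),(a',b'))=\ip{a}{b'}-\ip{a'}{b}$, and let $Z^\circ$ be the part of $Z$ over $E^\circ$. If the foliation is locally given by a Riemannian submersion onto $B$, then $Z^\circ$ is the pull-back of $T^*B$, and $\omega$ restricts to the pull-back of the canonical form. So $Z^\circ$ is a coisotropic submanifold. At $z=(p,\zeta)$ the $\omega$-complement of $T_zZ^\circ$ is the isotropic space
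\[
 W_z=\{(a,\nabla_a\zeta)\mid a\in\V_p\},
\]
where $\zeta$ is extended to a Bott-parallel, i.e.\ projectable, normal field along a plaque. The integral manifolds of $W$ are called \emph{characteristics}. Locally they are the graphs of Bott-parallel fields.

Let $g$ be a linear symplectic map with $gZ=Z$, and let $\operatorname{pr}\colon E\times E\to E$ be the first projection. For $z\in Z^\circ$ and a basis $(w_j)$ of $W_z$ put
\[
 J(g,z)=\Big\|\bigwedge_j\operatorname{pr}(gw_j)\Big\|\Big/\Big\|\bigwedge_j\operatorname{pr}(w_j)\Big\|.
\]
This is the factor by which $g$ changes the volume of the leaves.

\begin{Lem}\label{sympl}
Let $z\in Z^\circ$ and $q=\operatorname{pr}(gz)$.
\begin{enumerate}
\item[(a)] $\operatorname{pr}(gW_z)\subset\V_q$.
\item[(b)] $q$ is regular if and only if $J(g,z)\neq0$, and in this case $gW_z=W_{gz}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Near $gz$ the set $Z$ is a submanifold whose tangent space $T$ at $gz$ is the $\omega$-complement of $gW_z$. As $Z$ contains $\{q\}\times\Ho_q$, we have $0\times\Ho_q\subset T$. This is (a).

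If $q$ is regular, then $gW_z=W_{gz}$ and so $J(g,z)\ne0$. Conversely, $J(g,z)\ne0$ means $gW_z\cap(0\times E)=0$, or equivalently $T+(0\times E)=E\times E$. Then $\operatorname{pr}|_Z$ is a submersion near $gz$. Its fibres are open subsets of the horizontal spaces, which therefore vary smoothly near $q$.
\end{proof}

Since $J(\gamma_t,z)^2$ is a polynomial in $t$, a horizontal line that meets $E^\circ$ has only finitely many points outside $E^\circ$. Recall also that for Bott-parallel $\zeta$
\begin{equation}\label{bott}
 \nabla_a\zeta=-S_\zeta a-\mathcal O^*_\zeta a,
\end{equation}
where $\mathcal O$ is the O'Neill tensor. As $E$ is flat, O'Neill's formula shows that the norm of $\mathcal O$ is locally constant along the leaves in $E^\circ$.

\begin{Lem}\label{leaves}
Let $F$ be a leaf that meets $E^\circ$.
\begin{enumerate}
\item[(a)] $F\subset E^\circ$.
\item[(b)] The eigenvalues of $S_\zeta$ are constant for each Bott-parallel field $\zeta$ along a plaque of $F$.
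\item[(c)] The closure $\bar F$ is saturated and lies in $E^\circ$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Let $c\colon[0,1]\to F$ be a smooth curve with $c([0,1))\subset E^\circ$. It suffices to show that $p=c(1)$ is regular. By \eqref{bott} there is $C>0$ such that
\begin{equation}\label{bound}
 |\nabla_a\zeta|\le C|\zeta||a|
\end{equation}
along $c|_{[0,1)}$. So a Bott-parallel field $\zeta(s)$ along this curve has a limit $\eta\in\Ho_p$, and every $\eta\in\Ho_p$ arises in this way. If $|\eta|<1/C$, Lemma~\ref{sympl} shows that $c+\zeta$ is a vertical curve in $E^\circ$, along which the vertical spaces are $(I+\nabla\zeta)\V_{c(s)}$. By Lemma~\ref{curves}(b) the leaf through $p+\eta$ has the dimension of $F$, and $\V_{p+\eta}$ is within $O(|\eta|)$ of $\V_p$. Now apply Lemma~\ref{regular}(b).

(b) Let $P$ be the plaque. For each $t$ the map $p\mapsto p+t\zeta(p)$ sends $P$ into one leaf, by Lemmas~\ref{sympl}(a) and~\ref{curves}(a). By (a), the finite set of those $t$ for which $p+t\zeta(p)$ is not regular is independent of $p$.

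Let $t\neq0$ lie outside this set. Take a Bott-parallel frame $(\zeta_j)$, write $t\zeta=\sum b^0_j\zeta_j$, and put $e(p,b)=p+\sum b_j\zeta_j(p)$. Then $1/t$ is an eigenvalue of $S_{\zeta(p)}$ exactly if $e$ is singular at $(p,b^0)$. Near this point the maps $e(\cdot,b)$ are local diffeomorphisms into leaves. So if $\pi$ is a submersion defining $\F$ near $e(p,b^0)$, then $\pi\circ e$ depends only on $b$, and $e$ is singular exactly where $\pi\circ e$ is not a submersion. This condition is locally, hence globally, independent of $p\in P$. Thus all eigenvalues of all $S_{\zeta(p)}$ lie in one finite set, and by continuity they are constant.

(c) By (b) and \eqref{bott}, estimate \eqref{bound} holds on all of $F$ with one constant $C>0$. Put $\rho=1/C$. Geodesics of $F$ have curvature at most $C$, so points of $F$ at intrinsic distance $\rho$ are more than $\rho/2$ apart in $E$. If $p\in F$ and $|q-p|<\rho/4$, the distance from $q$ thus has an interior minimum on the compact intrinsic $\rho$-ball around $p$. So $q=p'+\zeta$ with $p'\in F$, $\zeta\in\Ho_{p'}$ and $|\zeta|<\rho$, and $q$ is regular by Lemma~\ref{sympl}(b). Hence $\bar F\subset E^\circ$. Finally, leaf closures of a regular foliation are saturated.
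\end{proof}

\begin{Prop}\label{closed}
The set $Z$ is closed, and $Z^\circ$ is dense in it. The set $E^\circ$ is the union of the leaves of maximal dimension.
\end{Prop}

\begin{proof}
Fix a leaf $F\subset E^\circ$ and let $m=\dim F$. As $\bar F$ is saturated, a shortest segment from any point to $\bar F$ is horizontal. By Lemma~\ref{sympl}(b) all leaves in $E^\circ$ therefore have dimension $m$.

Let $p_i\to p$ and $\Ho_{p_i}\to H$. We must show $H\subset\Ho_p$. Let $q_i\in\bar F$ be closest to $p_i$, and assume $q_i\to q$. Then $q\in E^\circ$ and $q-p\in H$. For $\eta\in H$ near $q-p$, the pair $(p+\eta,\eta)$ is a limit of elements of $Z$ and has a regular base point. So it lies in $Z$, and $\eta\in\Ho_p$. Thus $\Ho_p$ contains an open subset of $H$, hence all of $H$.

Next let $\zeta\in\Ho_p$, let $P$ be a plaque at $p$, and let $t>0$ be small. As regular points $q$ tend to $p+t\zeta$, the pairs $(q,t^{-1}\nabla f_P(q))\in Z^\circ$ tend to $(p+t\zeta,\zeta)$. Letting $t\to0$ proves density.

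Since $Z$ is closed and $E^\circ$ is dense, no leaf has dimension greater than $m$. If $\dim F_p=m$, closedness then makes $\Ho$ continuous at $p$, and Lemma~\ref{regular}(b) applies.
\end{proof}

\subsection{Equifocality}

\begin{Prop}\label{equi}
\begin{enumerate}
\item[(a)] Let $p,p'$ lie in one leaf and let $\zeta\in\Ho_p$. There is $\zeta'\in\Ho_{p'}$ of the same length such that $p+t\zeta$ and $p'+t\zeta'$ lie in one leaf for every $t\in\R$.
\item[(b)] If $S\neq\emptyset$ is saturated, then so is $\bar S$, and $d_S$ is constant on every leaf.
\end{enumerate}
\end{Prop}

\begin{proof}
(a) We may assume that $\zeta$ is small and that $p,p'$ are joined by a short smooth curve $c$ in a small plaque $P$. Since $Z$ is closed, for $q$ near $p$ the map $d\Pi\colon\V_q\to T_{\Pi(q)}P$ has a right inverse of norm at most $2$. The leaves are complete and $f_P$ is basic. So $c$ lifts to a smooth vertical curve $q(s)=c(s)+\zeta(s)$ with $\zeta(0)=\zeta$, where $\zeta(s)=\nabla f_P(q(s))$ has constant length.

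Now $c(s)+t\zeta(s)=\Theta(q(s))$ with $\Theta(q)=q+(t-1)\nabla f_P(q)$. Let $u$ be basic. On $E^\circ$ the field $\nabla f_P$ is Bott-parallel, so there $u\circ\Theta$ has horizontal gradient by Lemma~\ref{sympl}(a). By Proposition~\ref{closed} it is basic on its whole domain. Lemma~\ref{curves}(a) shows that $\Theta(q(s))$ stays in one leaf.

(b) If $q_i\in S$ tend to $p$, write $q_i=p_i+\zeta_i$ with $p_i\in F_p$, $\zeta_i\in\Ho_{p_i}$ and $\zeta_i\to0$. By (a), every point of $F_p$ is within $|\zeta_i|$ of $S$. So $\bar S$ is saturated. Shortest segments to $\bar S$ are then horizontal, and (a) gives the last claim.
\end{proof}

\section{An Affine Leaf and the Translations along It}\label{S2}

In this section we prove our main result.

\begin{Thm}\label{main}
Every transnormal system on $\R^N$ has a leaf which is an affine subspace, possibly a point. Every translation parallel to such a leaf maps leaves onto leaves.
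\end{Thm}

For singular Riemannian foliations the first assertion can also be obtained by combining \cite{Bol}, \cite{AR2} and \cite{FGLT}. We derive both assertions from the same argument.

\subsection{Convex Saturated Sets}

The following adapts the soul construction of Cheeger and Gromoll \cite{CG}, in the form used in \cite[Sect.~2.1]{Bol}.

\begin{Lem}\label{soul}
There is a saturated affine subspace $A$ that lies within bounded distance of a leaf.
\end{Lem}

\begin{proof}
Let $K$ be the closed convex hull of a leaf $L$. We first show that $K$ is saturated. Let $q\notin K$ and $q'\in F_q$. There are a unit vector $u$ and $\varepsilon>0$ with $\ip{q-l}{u}\ge\varepsilon$ for all $l\in L$, and so $d_L(q+ru)\ge r+\varepsilon$ for $r>0$. By Proposition~\ref{equi}(b), the closure of the leaf through $q+ru$ contains a point $o_r$ with $|o_r-q'|\le r$ and $d_L(o_r)\ge r+\varepsilon$. If $u'$ is a limit direction of $o_r-q'$ as $r\to\infty$, then $\ip{q'-l}{u'}\ge\varepsilon$ for all $l\in L$. Hence $q'\notin K$.

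Next, $d_L$ is bounded on $K$. Otherwise fix $p\in L$. Moving points within their leaf closures, we find $q_j\in K$ with $|q_j-p|=d_L(q_j)\to\infty$. A limit direction $u$ of $q_j-p$ satisfies $p+u\in K$, and also $\ip{l-p}{u}\le0$ for all $l\in L$. This is absurd.

Let $A\subset K$ be a nonempty closed convex saturated set of least dimension. If $A$ is not an affine subspace, it has a nonempty relative boundary $\partial A$. We claim that $\partial A$ is saturated. Suppose that $q\in\partial A$ and that $q'\in F_q$ is a relative interior point. The tangent cone of $A$ at $q$ contains $\V_q$, and $q'-q$ lies in its relative interior. Hence so does the horizontal part $\zeta$ of $q'-q$. For small $t>0$ the point $q+t\zeta$ is thus in the relative interior of $A$, and consequently $q-t\zeta\notin A$. By Proposition~\ref{equi}(a) some line through $q'$ also lies locally in $A$ on one side of $q'$ and outside $A$ on the other. This is impossible at a relative interior point.

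So $d_{\partial A}$ is constant on leaf closures, and it is concave on $A$. All leaf closures in $K$ meet a fixed compact ball, so $d_{\partial A}$ attains its maximum on $A$. The set where it does so is closed, convex, saturated and of smaller dimension than $A$, a contradiction.
\end{proof}

\subsection{Sliding Horizontal Vectors}

For the rest of this section let $A$ be \emph{any} subspace as in Lemma~\ref{soul}. Choose coordinates with $E=\R^k\times\R^n$ and $A=\R^k\times0$. We write elements of $E\times E$ as $z=(x,y,\xi,\eta)$, with base point $(x,y)$ and vector $(\xi,\eta)$. The group $\Gamma=\R\times\operatorname{SL}_2(\R)$ acts by the linear symplectic maps
\[
 \Big(t,\begin{pmatrix}a&b\\c&d\end{pmatrix}\Big)z=(x+t\xi,\ ay+b\eta,\ \xi,\ cy+d\eta).
\]
The second factor is the classical counterpart of the $\mathfrak{sl}_2$-action on basic polynomials in \cite{MR2}. We are interested in the first factor, the \emph{sliding flow}
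\[
 \phi_t(z)=(x+t\xi,y,\xi,\eta).
\]

\begin{Lem}\label{group}
Every $g\in\Gamma$ preserves $Z$, and $J(g,\cdot)$ is constant on characteristics.
\end{Lem}

\begin{proof}
Since $A$ is saturated, $(0,y)$ is horizontal at $(x,y)$. So $Z$ is invariant under $\sigma_s(z)=(x,y,\xi,\eta+sy)$, as well as under $\gamma_t$. The subgroup of $\Gamma$ generated by these maps projects onto $\operatorname{SL}_2(\R)$. Its intersection with $\operatorname{SL}_2(\R)$ is therefore a normal subgroup containing the $\sigma_s$, hence all of $\operatorname{SL}_2(\R)$. Thus the $\gamma_t$ and $\sigma_s$ generate $\Gamma$.

Let $z,z'$ lie on one characteristic. We have $J(\sigma_s,\cdot)=1$. For small $t$, the first variation of volume says that $\frac{d}{dt}\log J(\gamma_t,z)$ is minus the trace of the shape operator in the direction $\gamma_tz$. By Lemmas~\ref{sympl}(b) and~\ref{leaves}(b) we get $J(\gamma_t,z)=J(\gamma_t,z')$. Moreover $J(gh,z)=J(g,hz)J(h,z)$ whenever $hz\in Z^\circ$. Hence
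\[
 J(g,z)^2=J(g,z')^2\qquad\text{for }g=\gamma_{t_1}\sigma_{s_1}\cdots\gamma_{t_l}\sigma_{s_l},
\]
provided that the parameters are small. Both sides are polynomials in the parameters, so the identity holds for all of their values.
\end{proof}

\begin{Lem}\label{volume}
$J(\phi_t,z)=1$ for all $z\in Z^\circ$ and $t\in\R$.
\end{Lem}

\begin{proof}
Let $\mu$ be the measure on $Z^\circ$ given by Lebesgue measure on $E$ and on the horizontal spaces. Its density on $T_zZ^\circ$ is the product of the leaf volume on $W_z\cong\V_p$ and the symplectic volume on $T_zZ^\circ/W_z$. By Lemma~\ref{sympl}(b), $\phi_t$ maps the set where $J(\phi_t,\cdot)\ne0$ diffeomorphically onto an open subset of $Z^\circ$. It preserves the symplectic volume, so its Jacobian with respect to $\mu$ is $J(\phi_t,\cdot)$.

For $p\in E^\circ$ put
\[
 u_t(p)=\int_{\zeta\in\Ho_p,\ |\zeta|\le1}J(\phi_t,(p,\zeta))\,d\zeta .
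\]
Bott-parallel transport is a linear isometry, so $u_t$ is constant on leaves by Lemma~\ref{group}. The map $\phi_t$ fixes $y$ and $\zeta$, and it moves $x$ by at most $|t|$ when $|\zeta|\le1$. Hence for $t,\rho,R>0$
\begin{equation}\label{upper}
 \int_{E^\circ\cap\{|x|\le R,\ |y|\le\rho\}}u_t\ \le\ C_\rho(R+t)^k,
\end{equation}
where $C_\rho$ does not depend on $t$ or $R$.

Suppose that the polynomial $t\mapsto J(\phi_t,z)^2$ is not constant for some $z$. Choose $z_0=(p_0,\zeta_0)$ for which its degree is maximal. Rescaling $\zeta_0$ only rescales $t$, so we may assume $|\zeta_0|<1$. Near $z_0$ the degree is constant and the coefficients are continuous. So there are $\varepsilon,t_0>0$ such that the ball $B_\varepsilon(p_0)$ lies in $E^\circ$ and $u_t\ge\varepsilon t$ on it for all $t\ge t_0$. By Proposition~\ref{equi}(b), this ball meets the leaf through any point of the $\varepsilon$-neighbourhood $U$ of $F_{p_0}$. Thus $U\subset E^\circ$ and $u_t\ge\varepsilon t$ on $U$.

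As $|y|$ is constant on leaves, $U\subset\{|y|\le\rho\}$ for some $\rho$. As $A$ is within bounded distance of one leaf, it is within bounded distance of $F_{p_0}$. Counting disjoint $\varepsilon$-balls centred on $F_{p_0}$, we find $\kappa>0$ such that $U\cap\{|x|\le R\}$ has volume at least $\kappa R^k$ for large $R$. Now \eqref{upper} gives
\[
 \kappa\varepsilon tR^k\le C_\rho(R+t)^k .
\]
Letting $R\to\infty$ we obtain $\kappa\varepsilon t\le C_\rho$ for all $t\ge t_0$, a contradiction.
\end{proof}

\begin{Lem}\label{key}
Every $w=(\delta x,\delta y,\delta\xi,\delta\eta)\in W_z$ has $\delta\xi=0$.
\end{Lem}

\begin{proof}
Let $w_1,\dots,w_m$ be a basis of $W_z$ that is orthonormal in $E\times E$, and consider the polynomial
\[
 \Omega(t,s)=\bigwedge_{j=1}^m(\delta x_j+t\,\delta\xi_j,\ \delta y_j+s\,\delta\eta_j).
\]
For small real $s$ apply Lemma~\ref{volume} at the point $(x,y+s\eta,\xi,\eta)\in\Gamma z\cap Z^\circ$. It says that $\|\Omega(t,s)\|$ does not depend on $t\in\R$. A polynomial of constant norm is constant. So $\partial_t\Omega=0$ for real $t$ and small real $s$, and hence for all \emph{complex} $t$ and $s$.

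For real $\tau$ let $M(\tau)$ be the Hermitian Gram matrix of the vectors
\[
 (\delta x_j+i\tau\,\delta\xi_j,\ \delta y_j+i\,\delta\eta_j)\in\mathbb C^N .
\]
Then $\det M(\tau)=\|\Omega(i\tau,i)\|^2$ is constant. Since $W_z$ is isotropic,
\[
 M_{jl}(1)=\ip{w_j}{w_l}-i\,\omega(w_j,w_l)=\delta_{jl}.
\]
The diagonal entries are $M_{jj}(\tau)=1+(\tau^2-1)|\delta\xi_j|^2$. Differentiating the determinant at $\tau=1$ gives
\[
 0=\operatorname{tr}M'(1)=2\sum_j|\delta\xi_j|^2.\qedhere
\]
\end{proof}

\subsection{Translations}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $v\in\R^k\times0$. By Lemma~\ref{key}, the vector $(v,0)\in E\times E$ is $\omega$-orthogonal to every $W_z$. So this constant field is tangent to $Z^\circ$. Consequently $\V_{p+tv}=\V_p$ as long as the segment from $p$ to $p+tv$ stays in $E^\circ$. The same holds at neighbouring points, so the second fundamental form $\alpha$ of the leaves is constant along such a segment as well.

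Let $p$ be regular, and suppose that $q=p+t_0v$, $t_0>0$, is the first point of the ray that is not. Let $P$ be a plaque at $q$ and $a\in\V_p$. Since $f_P$ is basic,
\[
 \Hess f_P(a,a)=-\ip{\nabla f_P}{\alpha_p(a,a)}
\]
at $p+tv$ for $t<t_0$ close to $t_0$. In the limit we get $\Hess f_P(a,a)=0$ at $q$, that is, $a\in\V_q$. So $F_q$ has maximal dimension, and $q$ is regular by Proposition~\ref{closed}. This is a contradiction.

Hence translation by $v$ preserves $Z^\circ$, and therefore its closure $Z$. It maps vertical curves to vertical curves, so it permutes the leaves by Lemma~\ref{curves}.

In particular $\V$ is constant on $A$, and the leaves in $A$ are parallel affine subspaces. Their mutual distances are bounded, so $A$ is a single leaf. Finally, any affine leaf can serve as $A$.
\end{proof}

\begin{Rem}
Transnormality cannot be weakened to equidistance of closed connected sets. The level sets of the distance from a ray in $\R^2$ include no affine subspace.
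\end{Rem}

\section{The Induced Foliation}\label{S3}

From now on $F_0=\R^k\times0\subset\R^k\times\R^n$ is an affine leaf. We show that $\F$ induces the same partition in all layers $\{x\}\times\R^n$. For a leaf $F$ put $F(x)=\{y\mid(x,y)\in F\}$.

\begin{Thm}\label{induced}
The sets $F(0)$ are the leaves of a transnormal system $\G$ on $\R^n$, which is the cone over a transnormal system of the unit sphere. There is an action $\Phi$ of $\R^k$ on the set $\G$, continuous with respect to the distance of leaves and preserving it, such that the leaves of $\F$ are the sets
\begin{equation}\label{form}
 \{(x,y)\mid x\in\R^k,\ y\in\Phi(x)G\},\qquad G\in\G .
\end{equation}
In particular the induced foliation is $\tilde\F=\{\{x\}\times G\mid x\in\R^k,\ G\in\G\}$, and its leaves are equidistant.
\end{Thm}

\begin{proof}
By Lemma~\ref{group} the maps $z\mapsto(x,\lambda y,\xi,\lambda^{-1}\eta)$ preserve $Z$. So the homotheties $h_\lambda(x,y)=(x,\lambda y)$, $\lambda>0$, permute the leaves.

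Since $Z$ is closed, horizontal vectors near the origin satisfy $|\xi|\le|\eta|$. Applying homotheties and translations, we find $C$ with $|\xi|\le C|y||\eta|$ on all of $Z$. Dually, each $v\in\R^k$ lifts at each point $(x,y)$ to a vertical vector $(v,w)$ with
\begin{equation}\label{lift}
 |w|\le C|y||v| .
\end{equation}
A leaf $F$ is complete and $|y|$ is constant on it. Hence $F\to\R^k$ is a submersion along which all paths can be lifted orthogonally to the fibres. Lifting rays gives $F\cong\R^k\times F(0)$, so $F(0)$ is a connected submanifold.

A vector $\eta$ is normal to $F(0)$ at $y$ exactly if $(0,y,\xi,\eta)\in Z$ for some $\xi$. Then $(0,y+t\eta,\xi,\eta)\in Z$ by Lemma~\ref{group}. So $\G$ is transnormal. It is a cone since $\{0\}$ is a leaf and the $h_\lambda$ preserve $\F$.

By Theorem~\ref{main}, $F-(x,0)$ is a leaf, so $F(x)\in\G$. The rule $\Phi(x)F(0)=F(x)$ therefore defines an action, which is continuous by \eqref{lift}. For leaves $F,F'$ and $(x,y)\in F$, Proposition~\ref{equi}(b) gives
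\[
 \lambda^{-1}d(h_\lambda F,h_\lambda F')=\inf_{(x',y')\in F'}\big(\lambda^{-2}|x-x'|^2+|y-y'|^2\big)^{1/2}.
\]
By \eqref{lift} the right side tends to $d(y,F'(x))$ as $\lambda\to0$. The left side does not depend on $(x,y)$. So neither does $d(y,F'(x))$, and $\Phi$ preserves distances.
\end{proof}

This proves the first conjecture of \cite{Bol}. It also shows that $\F$ is a product whenever the leaf space of $\G$ in the unit sphere has discrete isometry group. This is the case for the isoparametric examples of \cite{FKM}, as predicted in \cite{Bol}.

The leaves of $\F$ are closed exactly if those of $\G$ are compact. In this case the theorem has a converse. We use two facts about submetries $\R^n\to Y$.
\begin{enumerate}
\item[(i)] Let $Y^l$ be the set of points whose tangent cone splits off $\R^l$ but not $\R^{l+1}$. Over each component of $Y^l$ the submetry is a fibre bundle \cite[Thm.~1.7]{KL}.
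\item[(ii)] If all fibres are topological manifolds, then they are smooth and the decomposition is transnormal, by \cite[Thm.~1.9]{KL} and \cite[Thm.~1.5]{LW}.
\end{enumerate}

\begin{Prop}\label{converse}
Let $\G$ be a transnormal system on $\R^n$ with compact leaves, one of which is $\{0\}$. Let $\Phi$ be a continuous isometric action of $\R^k$ on $Y=\R^n/\G$ that fixes this leaf. Then \eqref{form} defines a transnormal system with closed leaves. Up to congruence, every decomposition of Euclidean space into closed, connected, equidistant topological manifolds arises in this way.
\end{Prop}

\begin{proof}
The sets \eqref{form} are the fibres of the composition of submetries
\[
 \R^k\times\R^n\to\R^k\times Y\to(\R^k\times Y)/\R^k,
\]
where $\R^k$ acts diagonally. Each $\Phi$-orbit lies in one component of some $Y^l$. By (i) the set \eqref{form} is a fibre bundle over $\R^k$, hence homeomorphic to $\R^k\times G$, and (ii) applies. The last assertion follows from (ii) and Theorem~\ref{induced}.
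\end{proof}

\section{Screw Motions and Homogeneity}\label{S4}

We now assume that smooth vertical vector fields exist, and show that $\Phi$ is induced by rotations. In the notation $\F(\G,\Psi)$ of the introduction we allow $k=0$ and $n=0$.

\begin{Thm}\label{class}
A partition of Euclidean space is a singular Riemannian foliation if and only if it is congruent to some $\F(\G,\Psi)$.

Two foliations $\F(\G,\Psi)$ and $\F(\G',\Psi')$ of $\R^N$ are congruent if and only if $k=k'$ and there are $a\in\operatorname O(k)$ and $b\in\operatorname O(n)$ with $b\G=\G'$ and $b\Psi(x)G=\Psi'(ax)bG$ for all $x\in\R^k$ and $G\in\G$.
\end{Thm}

\begin{proof}
Let $\F$ be a singular Riemannian foliation, with $F_0$ and $\G$ as in Section~\ref{S3}. Let $\mathfrak g$ be the space of all $(v,B)\in\R^k\oplus\mathfrak{so}(n)$ such that the Killing field $(x,y)\mapsto(v,By)$ is vertical. The flows of these fields preserve every leaf, so $\mathfrak g$ is a Lie subalgebra.

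We claim that $\mathfrak g\to\R^k$ is onto. Given $v$, take a smooth vertical field $X=(X_1,X_2)$ with $X(0,0)=(v,0)$, and linearize it as in \cite{MR1}. By homothety invariance,
\[
 \big(X_1(0,\lambda y),\ \lambda^{-1}X_2(0,\lambda y)\big)\in\V_{(0,y)}
\]
for small $\lambda>0$. Letting $\lambda\to0$ gives $(v,By)\in\V_{(0,y)}$ for all $y$, where $B$ is the derivative of $X_2(0,\cdot)$ at $0$. As $|y|^2$ is basic, $B$ is skew. By Theorem~\ref{main}, $(v,By)$ is vertical at \emph{every} point $(x,y)$. This proves the claim.

As in \cite[Prop.~3.11]{Bol}, we now pass to the orthogonal complement of the kernel of $\mathfrak g\to\R^k$, using an invariant inner product on $\R^k\oplus\mathfrak{so}(n)$. It is an ideal of $\mathfrak g$ isomorphic to $\R^k$. So it is the graph of a linear map $\psi\colon\R^k\to\mathfrak{so}(n)$ with commuting values. Put $\Psi=\exp\circ\,\psi$. The screw motions $(x,y)\mapsto(x+v,\Psi(v)y)$ preserve every leaf, which means that $\Phi(v)G=\Psi(v)G$. For vertical fields $X$, the fields $y\mapsto X_2(0,y)-\psi(X_1(0,y))y$ are tangent to $\G$ and span its tangent spaces. So $\G$ is a singular Riemannian foliation and $\F=\F(\G,\Psi)$.

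Conversely, $\F(\G,\Psi)$ is the image of the product foliation $\{\R^k\times G\}$ under the diffeomorphism $(x,y)\mapsto(x,\Psi(x)y)$. So it has enough vertical fields. With $\psi=d\Psi_0$, a vector $(\xi,\eta)$ is horizontal at $(x,y)$ exactly if $\eta$ is $\G$-horizontal at $y$ and
\[
 \ip{\xi}{v}+\ip{\eta}{\psi(v)y}=0\qquad\text{for all }v\in\R^k.
\]
As $\psi(v)$ is skew, these conditions are invariant under the geodesic flow.

Finally, every affine leaf of $\F(\G,\Psi)$ projects onto $\R^k$ and has constant $|y|$. So it has the form $\R^k\times\{y_0\}$. The homotheties about this leaf and about $F_0$ preserve the foliation, and they generate the translation by $(0,y_0)$. Together with Theorem~\ref{main} this shows that a congruence can be modified to fix the origin. It then has the form $(a,b)$, and the stated conditions say precisely that such a map carries one foliation to the other.
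\end{proof}

We obtain the second conjecture of \cite{Bol}, again with no closedness assumption.

\begin{Cor}\label{hom}
A singular Riemannian foliation $\F$ of Euclidean space is homogeneous if and only if the foliation $\G$ induced in a normal space of an affine leaf is homogeneous.
\end{Cor}

\begin{proof}
If $\G$ is given by the orbits of a connected Lie subgroup of $\operatorname{SO}(n)$, then its Lie algebra lies in $\mathfrak g$ by Theorem~\ref{induced}. So $\mathfrak g$ spans all vertical spaces, and the corresponding connected group has the leaves as its orbits. Conversely, if $\F$ is homogeneous, then the leaves of $\G$ are the orbits of the identity component of the isotropy group of the origin.
\end{proof}

If all leaves have the same dimension, then $\G$ consists of points, and we recover the classification of \cite{GW1,GW2,SW,FGLT}. Radeschi \cite{Ra1} showed that singular Riemannian foliations of round spheres with leaves of dimension at most $3$ are homogeneous. Since the leaves of $\G$ have dimension $k$ less than those of $\F$, we get:

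\begin{Cor}
An equidistant foliation of Euclidean space is homogeneous if it has a $k$-dimensional affine leaf and no leaf of dimension greater than $k+3$. In particular this holds if the leaves are noncompact and of dimension at most $4$.\qed
\end{Cor}

\subsection*{Open Questions}

Our results reduce the classification to spheres, where it remains open.

For a transnormal system without smooth vertical fields we have not shown that the action $\Phi$ of Theorem~\ref{induced} is induced by rotations. By Proposition~\ref{converse}, for closed leaves this asks whether one-parameter groups of isometries of the leaf space of a sphere lift to groups of rotations. For orbit spaces of compact groups such lifts are provided by Mendes \cite{Men}. By Theorem~\ref{class}, they would exist in general if every transnormal system with closed leaves on Euclidean space were a singular Riemannian foliation. The latter is a special case of a well-known open problem, see \cite{LW,MR2}.

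\end{document}
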